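\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{mathtools, amssymb}
\usepackage{thmtools, thm-restate}
\usepackage[T1]{fontenc}
\usepackage[colorlinks, hypertexnames=false]{hyperref}
\usepackage{cleveref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mc}{\mathcal}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Undecidability of Good Reduction}
\author{Claude}
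\date{Autonomous unpublished manuscript}

\begin{abstract}
    We prove that, for every prime $p$, no algorithm decides whether a smooth projective variety over $\QQ$ has good reduction at $p$. The same holds for potentially good reduction. Both results are valid for varieties of one fixed dimension, whether models are required to be projective or only proper schemes. We also show that no algorithm decides whether a one-parameter family of smooth projective varieties in characteristic zero has a smooth filling. The varieties used in the proof are blow-ups of projective bundles over an abelian surface, and their Chow motives are all isomorphic.
\end{abstract}

\maketitle

\section{Introduction}

A smooth projective variety over a discretely valued field has \emph{good reduction} if it is the generic fiber of a smooth proper scheme over the valuation ring. For abelian varieties, this property is detected by the N\'eron--Ogg--Shafarevich criterion of Serre and Tate \cite{SerreTate}. Finding criteria for other varieties is a long-standing problem, for which the introduction of Liedtke and Matsumoto \cite{LM} is a useful guide. The definition itself provides no test, since it quantifies over all models of the variety. To our knowledge, it has remained open whether an effective criterion can exist in general.

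In this paper, models are always schemes, and the input of an algorithm is a list of homogeneous polynomials defining a smooth projective variety. Our first main result rules out every effective criterion, at every prime.

\begin{restatable*}{theorem}{GoodReduction}\label{thm:good_reduction}
    Let $p$ be a prime. No algorithm decides whether a smooth projective variety over $\QQ$ has good reduction at $p$, and no algorithm decides whether it has potentially good reduction at $p$. Both statements remain true if the models are required to be projective, and if the input is restricted to a suitable fixed dimension.
\end{restatable*}

The geometric counterpart of good reduction is the smooth filling problem, which asks whether a smooth family over a punctured disc extends smoothly across the puncture. Our second main result treats this problem over the formal disc.

\begin{restatable*}{theorem}{Filling}\label{thm:filling}
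    No algorithm decides whether a smooth projective variety over $\QQ(t)$ extends to a smooth proper scheme over $\CC[[t]]$. Likewise, no algorithm decides whether it extends to a smooth proper scheme over $\CC[[t^{1/e}]]$ for some $e \ge 1$.
\end{restatable*}

Both theorems come from a single construction. It produces varieties that either have good reduction in a strong sense or fail to acquire it over any larger valuation ring.

\begin{restatable*}{theorem}{Construction}\label{thm:construction}
    Let $R$ be $\ZZ_{(p)}$ or $\QQ[t]_{(t)}$, with fraction field $K$. There exist an integer $n$, a non-computable set $\Sigma$ of positive integers, and an algorithm that assigns to each positive integer $c$ a smooth projective variety $X_c$ of dimension $n$ over $K$, with the following properties.
    \begin{enumerate}
        \item If $c \in \Sigma$, then $X_c$ has a smooth projective model over $R$.
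        \item If $c \notin \Sigma$, then $X_c$ has no smooth proper model over any discrete valuation ring dominating $R$.
    \end{enumerate}
\end{restatable*}

The known positive results concern special classes of varieties. Tate \cite{Tate} gave an algorithm for elliptic curves. For curves of higher genus, the question is answered by the stable model \cite{DM}; see \cite{SSW} for a recent practical method for plane quartics. There are also monodromy criteria for K3 surfaces \cite{LM} and hyperk\"ahler manifolds \cite{KLSV}, under suitable hypotheses and with a broader notion of model.

The known negative results show that particular criteria fail. For example, Friedman \cite{Friedman} found degenerating quintic surfaces with trivial monodromy, and Chmiel and Oczko \cite{CO} disproved the N\'eron--Ogg--Shafarevich criterion for Calabi--Yau threefolds. Such examples leave room for finer obstructions, such as those studied by Lunardon and Nicaise \cite{LN}. Our results show that no computable obstruction is complete for all smooth projective varieties. Other undecidable problems in algebraic geometry are surveyed by Poonen \cite{PoonenSampler}.

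The proof has two parts. First, we translate Hilbert's tenth problem into the problem of extending a vector bundle with endomorphisms from an abelian surface to its integral model. This combines two known ideas. One is the use of endomorphisms of elliptic curves to model arithmetic, due to Denef \cite{Denef78} and Kim and Roush \cite{KR}. The other is the description of a projective variety by inclusions of linear subspaces, as in Reineke's theorem on quiver Grassmannians \cite{Reineke}. Second, we record this linear data in the center of a blow-up. The main difficulty is to recover the data from an arbitrary smooth proper model of the blow-up, which carries no given polarization. For this we use Mori's bend-and-break method \cite{Mori}, in the spirit of Wi\'sniewski's work on nef values in families \cite{Wis}, and the Castelnuovo--Severi inequality.

We now outline the remaining sections. After fixing notation, we prove a recognition lemma for projective bundles in \Cref{sec:bundles}. \Cref{sec:blowup} analyzes the smooth models of certain blow-ups. \Cref{sec:encoding} converts Diophantine equations into extension problems for vector bundles. In \Cref{sec:construction}, we combine these results to construct $X_c$. The undecidability theorems are deduced in \Cref{sec:applications}.

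\section{Notation}

Let $R$ be a discrete valuation ring with residue field $k$ and fraction field $K$ of characteristic zero. An \emph{extension} of $R$ is a discrete valuation ring that contains and dominates $R$. Schemes over $R$ are written in calligraphic letters. For such a scheme $\mc X$, we write $X$ for its generic fiber and $X_0$ for its special fiber. Varieties are geometrically integral.

A \emph{smooth model} of a smooth projective variety $X$ over $K$ is a smooth proper $R$-scheme $\mc X$ with generic fiber $X$. We use three standard facts about smooth models.
\begin{enumerate}
    \item The fiber $X_0$ is a variety, and $\Pic \mc X \to \Pic X$ is bijective. We use the same symbol for corresponding divisor classes on $X$, $\mc X$, and $X_0$.
    \item There is a specialization homomorphism of Chow rings $\CH^*(X) \to \CH^*(X_0)$. It commutes with pullback and pushforward along morphisms of smooth models \cite[Section~20.3]{Fulton}.
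    \item If $\mc B$ is an abelian scheme over $R$, every morphism $X \to B$ extends to a morphism $\mc X \to \mc B$ \cite[Section~1.2, Proposition~8]{BLR}.
\end{enumerate}

For a vector bundle $V$, we write $\PP(V)$ for the bundle of its rank one quotients. Let $\mc S$ be flat over $R$, and let $V$ be a vector bundle on $S$. A \emph{lattice} in $V$ is a vector bundle $\mc V$ on $\mc S$ with an identification $\mc V|_S = V$. We stress that lattices are locally free. We regard them as subsheaves of the direct image of $V$ on $\mc S$. If $\Delta \subset \mc S$ is a closed subscheme that is flat over $R$, then $\mc V|_\Delta$ is a lattice in $V|_{\Delta_K}$. A \emph{lattice over} an extension $R'$ is a lattice on $\mc S_{R'}$ in the base change of $V$.

\section{Preliminaries on Projective Bundles}\label{sec:bundles}

This section gives a criterion for a degeneration of projective bundles to be a projective bundle. Here $R$ is complete and $k$ is algebraically closed.

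Over $\CC$, results of the following type are due to H\"oring and Novelli \cite{HN} and Araujo and Druel \cite{AD}. We include a proof that also works in mixed characteristic. It rests on the following characterization, valid over any algebraically closed field \cite[Theorem~1.1]{Fujita}: a projective variety of dimension $r$ with an ample line bundle $L$ such that $L^r = 1$ and $h^0(L) \ge r+1$ is $(\PP^r, \OO(1))$.

\begin{lemma}\label{lem:bundle}
    Let $g \colon \mc Y \to \mc S$ be a morphism of normal integral schemes that are projective and flat over $R$, and let $L$ be a $g$-ample line bundle. Suppose that all fibers of $g$ have dimension $r$, and that the fiber over the generic point is $(\PP^r, \OO(1))$. Then $g_*L$ is locally free, and $(\mc Y, L) \cong (\PP(g_*L), \OO(1))$.
\end{lemma}
\begin{proof}
    We may replace $\mc S$ by the spectrum of its completed local ring $A$ at a closed point. By excellence, $A$ and $\mc Y$ remain normal. Let $F$ be the reduced closed fiber of $g$.

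    Let $O$ be a complete discrete valuation ring containing and dominating $A$, with residue field $\kappa$. The morphism $g$ is universally open by Chevalley's criterion \cite[14.4.4]{EGA}, so $\mc Y \times_A O$ is irreducible. Let $\mc Y_O$ be the normalization of its reduction. The special fiber $F_O$ of $\mc Y_O$ has degree one and no embedded points, so it is geometrically integral. Moreover, $h^0(F_O, L) \ge r+1$ by semicontinuity. Hence $F_O$ is a projective space, and
    \[
        \mc Y_O = \PP(\Lambda_O), \quad \text{where } \Lambda_O = H^0(\mc Y_O, L).
    \]
    The finite surjection $F_O \to F_\kappa$ has degree one, so it is the normalization. In particular, the normalization of $F$ is $\PP^r_k$.

    We claim that $g$ has a section through each smooth closed point $y$ of $F$. Choose $r$ elements of $\OO_{\mc Y, y}$ that restrict to regular parameters on $F$. Their zero scheme in $\Spec \OO_{\mc Y, y}$ is finite over $A$. Its preimage in $\mc Y_O$ is cut out by $r$ equations and meets $F_O$ in one reduced rational point, so it is a section. Therefore the generic fiber of the zero scheme is one rational point. The closure of this point is finite and birational over the normal ring $A$, which proves the claim.

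    Choose sections through $r+1$ smooth points of $F$ whose preimages span $\PP^r_k$, and trivialize $L$ along them. For every $O$, evaluation along these sections is an isomorphism $\Lambda_O \to O^{r+1}$. Thus, on the generic fiber of $g$, the sections $x_0, \dots, x_r$ of $L$ dual to these evaluations form a basis of every $\Lambda_O$.

    Let $y \in \mc Y$ be a closed point, and let $x$ generate $L$ at $y$. Take $O$ to be the completion of any discrete valuation ring of the function field of $\mc Y$ that dominates $\OO_{\mc Y, y}$. The tautological $O$-point of $\mc Y$ lifts to $\mc Y_O$, so the functions $x_i/x$ lie in $O$ and one of them is a unit. The normal ring $\OO_{\mc Y, y}$ is the intersection of these valuation rings. Hence the $x_i$ are regular and generate $L$. The resulting morphism $\mc Y \to \PP^r_A$ is finite and birational, so it is an isomorphism.
\end{proof}

The next lemma will be used to check the hypothesis on the fibers.

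\begin{lemma}\label{lem:dimension}
    Let $\mc Y \to \mc S$ be a morphism of smooth models such that $Y \to S$ factors through $\PP(V)$, where $V$ has rank $r$. Let $L$ be the pullback of $\OO(1)$. Then $L^r \cdot F = 0$ for every $r$-dimensional subvariety $F$ of a closed fiber of $\mc Y \to \mc S$.
\end{lemma}
\begin{proof}
    The relation $L^r = \sum_{i \ge 1} (-1)^{i-1} c_i(V) L^{r-i}$ specializes to $Y_0$. Classes of positive codimension on $S_0$ act trivially on $[F]$.
\end{proof}

\section{Smooth Models of a Blow-up}\label{sec:blowup}

Our aim in this section is to show that a smooth model of a suitable blow-up determines models of the center and of the ambient space. We continue to assume that $R$ is complete and that $k$ is algebraically closed. Only \Cref{thm:rigidity} is needed in later sections.

\subsection{Hypotheses on the Center}\label{subsec:hypotheses}

Let $\mc B$ be an abelian scheme of relative dimension two over $R$. Let $\mc T$ be a smooth model of a curve $T$ of genus $g_T \ge 1$. Let $V$ and $W$ be vector bundles on $B$ of ranks $\nu$ and $w$, and let $A$ be a line bundle of positive degree on $T$. Suppose that a surjection $V \boxtimes \OO_T \to W \boxtimes A$ induces a closed embedding
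\[
    Z \coloneqq \PP(W \boxtimes A) \hookrightarrow P \coloneqq \PP(V).
\]
Put $d = \dim Z = w+2$, and let $\eta$ be the generic point of $B$. We impose the following conditions.
\begin{equation}\label{cond:center}\tag{$\ast$}
    \nu \ge 4d+6, \quad \text{and $Z_\eta \subset \PP^{\nu-1}_\eta$ lies on no hypersurface of degree $2\nu$.}
\end{equation}

Let $X \to P$ be the blow-up along $Z$, let $E$ be its exceptional divisor, and let $H$ be the pullback of $\OO_P(1)$. Then $E \to Z$ is a $\PP^m$-bundle, where $m = \nu - d$. We have $\Pic X = \Pic B \oplus \ZZ H \oplus \ZZ E$, and
\begin{equation}\label{eq:relations}
    -K_X \equiv \nu H - mE \pmod{\Pic B}, \qquad H^{d+1} \cdot E = 0 \ \text{ in } \CH^*(X).
\end{equation}

Fix a smooth model $\mc X$ of $X$, and let $\mc E$ be the closure of $E$. The relations \eqref{eq:relations} specialize to $X_0$, and $X \to B$ extends to $f \colon \mc X \to \mc B$. We call a subvariety of $X_0$ \emph{vertical} if $f$ maps it to a point. For $\tau \in \QQ$, set
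\[
    D_\tau \coloneqq H - \tau E.
\]
All intervals below are nonempty open intervals in $\QQ$.

\subsection{Projectivity of the Model}

We first show that $D_\tau$ is positive near each point of $X_0$, for some $\tau$ depending on the point.

\begin{lemma}\label{lem:local_positivity}
    Let $U \subset \mc X$ be an affine open subset meeting $X_0$. There is an interval $I \subset (0, 1/2)$ such that $D_\tau \cdot C > 0$ for all $\tau \in I$ and all vertical curves $C$ meeting $U$.
\end{lemma}
\begin{proof}
    The complement of $U$ is a union of prime divisors other than $X_0$. Let $G$ be the sum of those different from $\mc E$, and write $G \equiv aH - bE$ modulo $\Pic B$. Then $G_\eta$ is the strict transform of the zero scheme of a form $F$ of degree $a$ that has multiplicity $b$ along $Z_\eta$.

    If $b = 0$, then $U_\eta$ is obtained from $\{F \ne 0\}$ by removing or blowing up a nonempty smooth subvariety of codimension at least two. This is impossible because $U_\eta$ is affine. Hence $b > 0$. Let $\mathfrak q$ be the homogeneous prime ideal of $Z_\eta$. In a polynomial ring in $\nu$ variables over a field, symbolic powers satisfy $\mathfrak q^{(\nu b)} \subset \mathfrak q^b$ \cite{ELS, HH}. Thus $F^\nu \in \mathfrak q^b$, and \eqref{cond:center} gives $\nu a \ge 2\nu b$. Consequently, $0 < b/a \le 1/2$.

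    For a vertical curve $C$ meeting $U$, we have
    \[
        a D_\tau \cdot C = G \cdot C + (b - a\tau) E \cdot C.
    \]
    If $U$ is disjoint from $\mc E$, then $G \cdot C$ and $E \cdot C$ are non-negative and not both zero. Otherwise, $U$ is the complement of $G$, so $G \cdot C > 0$. In this case, the global sections of $\OO(jG + \mc E)$ generate it on $U$ for some $j > 0$, so $E \cdot C \ge -j\, G \cdot C$. In both cases, a sufficiently short interval with right endpoint $b/a$ has the required property.
\end{proof}

\begin{proposition}\label{prop:projective}
    The class $D_\tau$ is $f$-ample for all sufficiently small $\tau > 0$. In particular, $\mc X$ is projective and $H$ is nef on every fiber of $f$.
\end{proposition}
\begin{proof}
    We begin with an observation of Kleiman \cite{Kleiman}. Let $S$ be a closed subset of a closed fiber of $f$. If $D_\tau$ is nef on $S$ for all $\tau$ in an interval, then it is ample on $S$ for these $\tau$. Indeed, let $Y \subset S$ be a subvariety of dimension $s \ge 1$, and let $G$ be the boundary divisor of an affine open subset of $\mc X$ meeting $Y$. Then $G|_Y$ is effective and nonzero, and $D_\tau - \epsilon G$ is nef on $S$ for small $\epsilon > 0$. By induction on $s$,
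    \[
        D_\tau^s \cdot Y \ge \epsilon\, D_\tau^{s-1} \cdot G \cdot Y > 0,
    \]
    and the Nakai--Moishezon criterion applies.

    Cover $X_0$ by affine open subsets $U_1, \dots, U_r$ of $\mc X$, with intervals $I_1, \dots, I_r$ as in \Cref{lem:local_positivity}. After shrinking and reordering the intervals, we may assume that $I_0 < I_1 < \dots < I_r$, where $I_0$ is an additional interval with left endpoint $0$. Put $U_0 = \emptyset$ and $S_i = X_0 \setminus \bigcup_{j < i} U_j$. We claim that
    \begin{equation}\label{eq:induction}
        D_\tau \cdot C > 0 \quad \text{for all $\tau \in I_i$ and all vertical curves $C \subset S_i$.}
    \end{equation}
    By the observation, the case $i = 0$ proves the proposition.

    Our proof of \eqref{eq:induction} uses only $X_0 \to B_0$, the relations \eqref{eq:relations} on $X_0$, and the restrictions to $X_0$ of the open sets, divisors, and sections appearing in \Cref{lem:local_positivity} for $U_1, \dots, U_r$. If $k$ has characteristic zero, these data and a curve violating \eqref{eq:induction} can be spread out and specialized to positive characteristic. Hence we may assume that $k$ has positive characteristic.

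    We use descending induction on $i$. The case $i = r$ holds because $S_r \subset U_r$. Suppose that the claim holds for $i+1$ but fails for $i$, with witnesses $\tau \in I_i$ and $C$. Then $C$ misses $U_i$, so it lies in
    \[
        S \coloneqq S_{i+1} \cap f^{-1}(f(C)).
    \]
    Fix $\tau' \in I_{i+1}$. By induction and the observation, $D_{\tau'}$ is ample on $S$. Call an effective vertical $1$-cycle $\Gamma$ \emph{bad} if $D_\tau \cdot \Gamma \le 0 < D_{\tau'} \cdot \Gamma$. For such a cycle, put $e = -E \cdot \Gamma$. Then
    \begin{equation}\label{eq:bad}
        e > 0, \qquad -\frac{e}{2} < H \cdot \Gamma < 0, \qquad -K_{X_0} \cdot \Gamma > \left(m - \frac{\nu}{2}\right) e \ge (d+3) e.
    \end{equation}
    A bad irreducible curve has non-positive degree for all $D_{\tau''}$ with $\tau'' \le \tau$, so it misses $U_0, \dots, U_i$. Consequently, all deformations in $X_0$ of a bad curve in $S$, with one point fixed, remain in the projective scheme $S$.

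    Recall that the deformations of a morphism $\phi \colon C' \to X_0$ from a smooth projective curve, with one point fixed, form a space of dimension at least
    \[
        -K_{X_0} \cdot \phi_*C' - g(C') \dim X_0
    \]
    \cite[II.1.7]{Kollar}. When $X_0$ is only proper, this is an algebraic space \cite{Artin}, with the same obstruction theory.

    We first show that $S$ contains a bad rational curve. Suppose that it does not. Let $C'$ be the normalization of $C$, and let $\phi \colon C' \to S$ be a morphism such that $\phi_*C'$ is bad and $-K_{X_0} \cdot \phi_*C' > g(C') \dim X_0$. Bend-and-break \cite[Corollary~1.7]{KM} gives a numerical equivalence
    \[
        \phi_* C' \equiv \phi'_* C' + \Gamma,
    \]
    where $\phi' \colon C' \to S$ is a morphism and $\Gamma$ is a nonzero effective sum of rational curves in $S$. Our assumption gives $D_\tau \cdot \Gamma > 0$. Thus $\phi'$ has smaller degree than $\phi$ with respect to both $D_\tau$ and $D_{\tau'}$. Apply this to the composite of $C' \to C$ with a high power of Frobenius. We obtain a morphism of negative $D_\tau$-degree. Composing with Frobenius again, and replacing $C'$ by its Frobenius twists, we obtain a morphism $C' \to S$ of $D_\tau$-degree less than $-g(C') \dim X_0$. By \eqref{eq:bad}, the breaking step applies to every such morphism. This is absurd for one of least $D_{\tau'}$-degree.

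    Now let $\Gamma \subset S$ be a bad rational curve of least $D_{\tau'}$-degree. Its deformations through a fixed point form an unsplit family, since a reducible or multiple limit would have a bad component of smaller degree. Let $Y \subset S$ be the locus swept out by an irreducible component of this family. By the standard properties of unsplit families through a point \cite[II.4.21, IV.2.5, and IV.2.6]{Kollar}, every curve in $Y$ is numerically proportional to $\Gamma$, and
    \[
        s \coloneqq \dim Y \ge -K_{X_0} \cdot \Gamma - 1 \ge d+2.
    \]
    By \eqref{eq:bad}, both $H|_Y$ and $E|_Y$ are numerically equivalent to nonzero multiples of the ample class $D_{\tau'}|_Y$. Hence $H^{d+1} \cdot E \cdot D_{\tau'}^{s-d-2} \cdot Y \ne 0$, contradicting \eqref{eq:relations}.
\end{proof}

\subsection{The Exceptional Divisor}

We next extend the projective bundle $E \to Z$ over $R$. Fix a projective embedding of $\mc X$. The Chow forms of the fibers of $E \to Z$ define an injective morphism from $Z$ to a projective space. Let $\mc Z$ be the normalization of the closure of its image over $R$, and let $\mc U$ be the normalization of the closure of $E$ in $\mc Z \times_R \mc X$. We obtain morphisms
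\[
    g \colon \mc U \to \mc Z \quad \text{and} \quad \rho \colon \mc U \to \mc E,
\]
whose generic fibers are $E \to Z$ and the identity of $E$. Write $\xi$ for the class $-E$ and for its pullbacks.

\begin{lemma}\label{lem:U}
    There is a vector bundle $\mc G$ on $\mc Z$ such that $(\mc U, \xi) \cong (\PP(\mc G), \OO(1))$. Moreover, $\mc E$ is normal.
\end{lemma}
\begin{proof}
    A closed fiber of $g$ maps finitely onto the support of the corresponding cycle, so it has dimension $m$. This cycle is a specialization of fibers of $E \to Z$. Hence its components are vertical, and its intersection with $H$ and $m-1$ hyperplanes is zero. Since $H$ is nef on the cycle, it is numerically trivial there. By \Cref{prop:projective}, $\xi$ is $g$-ample, and \Cref{lem:bundle} gives the first assertion.

    Since $Z_0$ is connected, all lines in closed fibers of $g$ have the same numerical class $\ell$ in $X_0$. Their images cover $E_0$, and $E \cdot \ell = -1$. Some component of the divisor $E_0 \subset X_0$ is therefore negative on $\ell$, and it contains all these images. Thus $E_0$ is irreducible, and its multiplicity divides $E \cdot \ell$. It follows that the Cartier divisor $\mc E \subset \mc X$ is regular in codimension one, so it is normal.
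\end{proof}

It remains to exclude the possibility that distinct limits of fibers meet. This is where we use the curve $T$.

\begin{lemma}\label{lem:finite}
    The morphism $\rho \colon \mc U \to \mc E$ is an isomorphism.
\end{lemma}
\begin{proof}
    By \Cref{lem:U}, it suffices to show that $\rho$ is finite. Suppose that $\rho$ contracts a curve in $U_0$. This curve does not lie in a fiber of $g$. Let $\Gamma$ be the normalization of its image in $Z_0$, and put $Y = \PP(\mc G|_\Gamma)$, with fiber class $F$.

    The numerical classes of curves on $Y$ are spanned by a line and a multisection that is contracted in $X_0$. Hence $H$ is numerically trivial on $Y$, and $Y \to B_0$ is constant. The cycles parametrized by $\Gamma$ vary, so the image of $Y$ in $X_0$ has dimension $m+1$. \Cref{prop:projective} now gives
    \begin{equation}\label{eq:positive}
        \xi^{m+1} \cdot Y > 0.
    \end{equation}

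    We compute this number in a second way. Let $j \colon E \to X$ be the inclusion, let $q \colon E \to T$ be the projection, and let $N$ be the normal bundle of $Z$ in $P$. By \cite[Proposition~6.7(a)]{Fulton}, the pullback of $[Z]$ to $X$ is $\sum_{i=0}^m \xi^{m-i} j_* c_i(N)$. The Chern classes of $N$ are polynomials in $H$, classes from $B$, and divisor classes from $T$. Modulo $H$ and $\CH^{>0}(B)$, we therefore have $c_1(N) = wA + K_T$ and $c_i(N) = 0$ for $i \ge 2$. Thus
    \begin{equation}\label{eq:key}
        \xi^{m+1} \equiv \xi^{m-1} \cdot j_* q^*(wA + K_T)
    \end{equation}
    modulo the ideal of $\CH^*(X)$ generated by $H$ and $\CH^{>0}(B)$. After specialization, this ideal contributes nothing to intersection numbers on $Y$.

    Let $\Omega \subset T \times X$ be the graph of $q$. It is smooth of codimension two, and the self-intersection formula gives $\Omega^2 = \xi \cdot K_T \cdot \Omega$. Specialize $\Omega$ and pull it back to $T_0 \times Y$, which is a $\PP^m$-bundle over the surface $T_0 \times \Gamma$. The result has the form
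    \[
        \alpha_0 \xi^2 - \alpha_1 \xi + \alpha_2, \quad \text{where } \alpha_i \in \CH^i(T_0 \times \Gamma).
    \]
    As $m \ge 4$, we may compare the coefficients of $\xi^4$ and $\xi^2$ in the self-intersection formula. This gives $\alpha_0 = 0$ and
    \[
        \alpha_1^2 = (2 - 2g_T)\mu, \quad \text{where } \mu \coloneqq \alpha_1 \cdot (\{\mathrm{pt}\} \times \Gamma).
    \]
    The pushforward of $\Omega$ to $X$ is $-\xi$, so $\alpha_1 \cdot (T_0 \times \{\mathrm{pt}\}) = 1$. The Castelnuovo--Severi inequality on $T_0 \times \Gamma$ therefore reads $\alpha_1^2 \le 2\mu$. Since $g_T \ge 1$, we conclude that $\mu \ge 0$.

    Finally, $j_*q^*(wA + K_T)$ is the pushforward of $\Omega \cdot (wA + K_T)$. Its class on $Y$ is thus numerically equivalent to $-\mu \deg(wA + K_T)\, \xi F$. By \eqref{eq:key},
    \[
        \xi^{m+1} \cdot Y = -\mu \deg(wA + K_T) \le 0,
    \]
    which contradicts \eqref{eq:positive}.
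\end{proof}

From now on, we identify $\mc E$ with $\PP(\mc G)$.

\begin{lemma}\label{lem:center}
    There is a lattice $\mc F$ in $W \boxtimes A$ on $\mc B \times_R \mc T$ such that $\mc Z = \PP(\mc F)$. Its tautological class $H$ is ample over $\mc B$.
\end{lemma}
\begin{proof}
    Let $z \in Z_0$ be a closed point, and let $\ell$ be a line in $g^{-1}(z)$. Consider the surjection of vector bundles $\Omega^1_{X_0}|_\ell \to \Omega^1_{E_0}|_\ell$. Its source has rank $m+d+1$ and degree $-m$. Its target has rank $m + \dim T_z Z_0$ and degree $-m-1$. It is therefore not an isomorphism, so $\dim T_z Z_0 \le d$. Hence $\mc Z$ is a smooth model of $Z$. Since $\mc T$ embeds in its Jacobian, the projection of $Z$ extends to $\mc Z \to \mc B \times_R \mc T$.

    For large $j$, the class $jH - E$ is $f$-ample, so the vector bundle $\mc G(jH)$ is ample over $\mc B$. Its determinant is then ample over $\mc B$ \cite[Section~2]{Hartshorne}. Since $\mc G|_Z = N^\vee$, this determinant equals
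    \[
        \big(j(m+1) + w - \nu\big) H - (wA + K_T)
    \]
    modulo $\Pic B$. The class $wA + K_T$ is nef, so $H$ is ample over $\mc B$. By \Cref{lem:dimension}, all fibers of $\mc Z \to \mc B \times_R \mc T$ have dimension $w-1$. \Cref{lem:bundle} completes the proof.
\end{proof}

\subsection{Recovering the Ambient Space}

We can now contract $\mc E$, following the usual proof of Castelnuovo's criterion.

\begin{theorem}\label{thm:rigidity}
    In the setting of \Cref{subsec:hypotheses}, suppose that \eqref{cond:center} holds and that $X$ has a smooth model. Then there are lattices $\mc V$ in $V$ and $\mc F$ in $W \boxtimes A$ such that the given surjection extends to a surjection $\mc V \boxtimes \OO_{\mc T} \to \mc F$, and the induced morphism $\PP(\mc F) \to \PP(\mc V)$ is injective on closed points.
\end{theorem}
\begin{proof}
    Fix a large integer $j$, and work over an affine open subset of $\mc B$. The class $jH - E$ is ample on $\mc X$, and $\mc G(jH) \oplus \OO(jH)$ is ample on $\mc Z$. For large $l$, Serre vanishing gives $H^1(\mc X, ljH - lE) = 0$ and
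    \[
        \bigoplus_{i=0}^{l} H^1(\mc E, ljH - iE) = H^1\big(\mc Z, \Sym^l(\mc G(jH) \oplus \OO(jH))\big) = 0.
    \]
    By descending induction on $i$, we obtain $H^1(\mc X, ljH - E) = 0$. Hence $ljH$ has no base points on $\mc E$. It has none elsewhere, because $l(jH - E)$ is globally generated.

    Thus $H$ is semiample over $\mc B$. Let $\sigma \colon \mc X \to \mc P$ be the associated morphism with connected fibers. Then $\mc P$ is normal, with generic fiber $P$. The class $ljH$ descends to $\mc P$ whenever $j$ is large and $l$ is large in terms of $j$. Taking differences shows that $H$ descends to a line bundle, which is ample over $\mc B$. A subvariety of dimension $\nu$ in a closed fiber of $\mc P \to \mc B$ would be dominated by a vertical subvariety of $X_0$ of the same dimension, contradicting \Cref{lem:dimension}. Therefore $\mc P = \PP(\mc V)$ for a lattice $\mc V$ in $V$, by \Cref{lem:bundle}.

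    The restriction $\sigma|_{\mc E}$ factors through $\mc Z = \PP(\mc F)$, which gives the required surjection. A curve $C \subset X_0$ contracted by $\sigma$ satisfies $E \cdot C < 0$ by \Cref{prop:projective}, so it lies in $\mc E$. By \Cref{lem:center}, it lies in a fiber of $g$. Since $\sigma$ has connected fibers, $\mc Z \to \mc P$ is injective on closed points.
\end{proof}

\section{Encoding Diophantine Equations}\label{sec:encoding}

In this section, we reduce Hilbert's tenth problem to the existence of lattices that are stable under given endomorphisms. From now on, $(R, \pi)$ is $(\ZZ_{(p)}, p)$ or $(\QQ[t]_{(t)}, t)$.

Choose an elliptic curve $J_0$ over $k$ as follows. If $k = \QQ$, take a curve without complex multiplication. If $k = \mathbb F_p$, take an ordinary curve whose endomorphism ring is a maximal order, which exists by \cite[Theorems~4.1 and~4.2]{Waterhouse}. The ring $\mathfrak o \coloneqq \End J_0$ is then $\ZZ$ or the ring of integers of an imaginary quadratic field, and it does not grow under field extensions. Lift $J_0$ to an elliptic curve $\mc J$ over $R$, and put
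\[
    \mc B \coloneqq \mc J \times_R \mc J,
\]
with projections $x, y \colon \mc B \to \mc J$.

\subsection{From Equations to Morphisms}

Fix a listable, non-computable set $\Sigma$ of positive integers. Every listable set is Diophantine over $\ZZ$ \cite{Matiyasevich}, and $\ZZ$ is Diophantine in the ring of integers of any quadratic field \cite{Denef75}. After introducing auxiliary variables, we obtain a finite system of equations of the forms
\begin{equation}\label{eq:system}
    a_i = \alpha \quad (\alpha \in \mathfrak o), \qquad a_i + a_j = a_l, \qquad a_i a_j = a_l,
\end{equation}
such that a positive integer $c$ lies in $\Sigma$ if and only if the system has a solution in $\mathfrak o$ with $a_1 = c$.

In the next lemma, $S_i$ denotes the $R$-module of forms of degree $i$ on $\PP^N$. For an element $Q \in H^0(\mc B, \mc M) \otimes S_\delta$, we write $Q(u) = 0$ if $Q$ vanishes on the graph of a map $u$ to $\PP^N$.

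\begin{lemma}\label{lem:morphisms}
    There exist positive integers $N$, $\delta$, $q$ and a point $v \in \PP^N(k)$ with the following property. Given $c$, one can compute a very ample line bundle $\mc M$ on $\mc B$ and elements $Q_1, \dots, Q_q \in H^0(\mc B, \mc M) \otimes S_\delta$ satisfying the conditions below.
    \begin{enumerate}
        \item If $c \in \Sigma$, there is a morphism $u \colon B_0 \to \PP^N_k$ with $u(0) = v$ and $Q_j(u) = 0$ for all $j$.
        \item If, over some field extension of $k$, such a morphism exists on an open neighborhood of $0$, then $c \in \Sigma$.
    \end{enumerate}
\end{lemma}
\begin{proof}
    For homomorphisms $f, g \colon B_0 \to J_0$, write $f \mid g$ if $g \in \mathfrak o f$. For each variable $a_i$, introduce unknown homomorphisms $f_i$ and $g_i$ subject to
    \[
        x \mid f_i, \qquad y \mid g_i, \qquad (x + y) \mid (f_i + g_i).
    \]
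    These conditions say that $f_i = a_i x$ and $g_i = a_i y$ for a single $a_i \in \mathfrak o$. The equations \eqref{eq:system} become
    \[
        f_i = \alpha x, \qquad f_i + f_j = f_l, \qquad (x + g_i) \mid (f_j + g_l),
    \]
    respectively, and $a_1 = c$ becomes $f_1 = cx$. In each divisibility condition, the left-hand side is a split surjection, given the preceding conditions.

    Fix a nonconstant morphism $z \colon J_0 \to \PP^1$ with $z(0) = 0$. We replace each condition $f \mid g$ by the equation
    \begin{equation}\label{eq:divisibility}
        h \cdot (z \circ f) = (z \circ g)^2,
    \end{equation}
    homogenized on $(\PP^1)^3$, where $h$ is a new unknown map to $\PP^1$ with $h(0) = 0$. If $g = \alpha f$, then the function $(z \circ \alpha)^2 / z$ on $J_0$ vanishes at $0$. Its composite with $f$ is a morphism $h \colon B_0 \to \PP^1$ satisfying \eqref{eq:divisibility}. Conversely, suppose that $f$ is a split surjection and that \eqref{eq:divisibility} holds near $0$. Then $z \circ g$ vanishes on the elliptic curve $\ker f$. Hence $g$ vanishes on $\ker f$, and $f \mid g$.

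    A morphism from a neighborhood of $0$ in $B_0$ to $J_0$ that preserves the origin extends to a homomorphism. This also holds over every extension of $k$. We may therefore collect all the unknowns into one map $u$ to a product of copies of $J_0 \subset \PP^2$ and $\PP^1$. Embed this product in $\PP^N$ by the Segre embedding, and let $v$ be the image of $(0, \dots, 0)$. The equations above define a closed subscheme of $B_0 \times \PP^N$ for which (1) and (2) hold.

    Only the equation $f_1 = cx$ depends on $c$. It is given by a fixed number of linear forms on $\PP^N$ with coefficients in $(cx)^*\OO_{J_0}(1)$, and this line bundle is generated by three sections. Take $\mc M = \mc M' \otimes (cx)^*\OO_{\mc J}(1)$, where $\mc M'$ is a fixed, sufficiently positive, very ample line bundle. Multiplying by monomials and generating sections, we obtain $q$ equations of degree $\delta$ with coefficients in $\mc M|_{B_0}$, where $q$ and $\delta$ do not depend on $c$. They lift to $R$ because $H^1(B_0, \mc M|_{B_0}) = 0$.
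\end{proof}

\subsection{From Morphisms to Lattices}

A point of $\PP^N$ is determined by the linear forms that vanish on it. Whether it satisfies an equation of degree $\delta$ can be read from the inclusion of these forms, multiplied by monomials, in a hyperplane of $S_\delta$. We impose such inclusions on lattices.

\begin{definition}
    Let $W$ be a vector bundle on $B$. A \emph{constraint} on $W$ is a pair $(\Delta, \gamma)$, where $\Delta$ is one of $\mc B$, $\mc J \times 0$, and $0 \times \mc J$, and $\gamma$ is an endomorphism of $W|_{\Delta_K}$. A lattice $\mc W$ \emph{satisfies} the constraint if $\gamma$ maps $\mc W|_\Delta$ into itself.
\end{definition}

\begin{proposition}\label{prop:lattices}
    Given $c$, one can compute a vector bundle $\mc W^\circ$ on $\mc B$ and constraints $(\Delta_1, \gamma_1), \dots, (\Delta_s, \gamma_s)$ on its generic fiber $W$ with the following properties.
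    \begin{enumerate}
        \item The rank $w$ of $W$ and the number $s$ are independent of $c$. Every $\gamma_j$ is unipotent.
        \item The bundle $\mc W^\circ$ is a direct sum of line bundles with globally generated duals, one of which is $\OO_{\mc B}$.
        \item If $c \in \Sigma$, then some lattice $\mc W$ with $\pi \mc W^\circ \subset \mc W \subset \mc W^\circ$ satisfies all the constraints.
        \item If a lattice over an extension of $R$ satisfies all the constraints, then $c \in \Sigma$.
    \end{enumerate}
\end{proposition}
\begin{proof}
    We first ignore the requirement that the $\gamma_j$ be unipotent. Let $r = (x, 0) \colon \mc B \to \mc B$, and put
    \[
        \mc L^\circ = \OO \oplus \mc M^{-1} \oplus (S_1 \otimes \OO) \oplus (S_\delta \otimes \OO), \qquad \mc W^\circ = \mc L^\circ \oplus r^* \mc L^\circ.
    \]
    Let $L$ be the generic fiber of $\mc L^\circ$. Let $I_i \subset S_i$ consist of the forms whose reductions vanish at $v$. In the fiber $L|_0$, consider the lattice
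    \[
        \Lambda = R \oplus \mc M^{-1}|_0 \oplus I_1 \oplus I_\delta.
    \]
    We impose the following endomorphisms, each extended by zero on the other summands.
    \begin{enumerate}
        \item[(a)] On $\mc B$, the projections onto the four displayed summands of $L$.
        \item[(b)] On $\mc B$, the coefficient maps $S_i \otimes \OO \to \OO$ for $i = 1, \delta$, the multiplications $S_1 \otimes \OO \to S_\delta \otimes \OO$ by the monomials of degree $\delta - 1$, and the maps $Q_j \colon \mc M^{-1} \to S_\delta \otimes \OO$.
        \item[(c)] On $\mc J \times 0$, where $L$ and $r^*L$ coincide, the interchange of these two summands.
        \item[(d)] On $0 \times \mc J$, where $r^*L = L|_0 \otimes \OO$, the elements of a basis of $\End_R \Lambda$.
    \end{enumerate}

    Suppose that $c \in \Sigma$, and take $u$ as in \Cref{lem:morphisms}(1). Define
    \[
        \mc I_i = \ker\big(S_i \otimes \OO_{\mc B} \to u^*\OO(i)\big).
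    \]
    The target is locally isomorphic to $\OO_{\mc B}/\pi$. Hence $\mc I_i$ is locally free, and its restriction to the zero section is $I_i$. Put $\mc L = \OO \oplus \mc M^{-1} \oplus \mc I_1 \oplus \mc I_\delta$. Then $\mc W = \mc L \oplus r^*\mc L$ satisfies (a)--(d), which proves (3).

    Conversely, suppose that a lattice $\mc W$ over an extension $R'$ satisfies (a)--(d). By (a), it is the direct sum of a lattice $\mc L$ in $L$ and a lattice in $r^*L$. Moreover, $\mc L$ is a sum of lattices in the four summands. By (c) and (d), the lattice $\mc L|_0$ is stable under $\End_R \Lambda$. After rescaling $\mc W$, we may therefore assume that $\mc L|_0 = \Lambda \otimes R'$. Two lattices in a line bundle differ by a multiple of the special fiber, which can be read off along the zero section. Thus
    \[
        \mc L = \OO \oplus \mc M^{-1} \oplus \mc I_1 \oplus \mc I_\delta
    \]
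    for some lattices $\mc I_i$, and (b) gives $\mc I_i \subset S_i \otimes \OO$.

    The quotient $(S_i \otimes \OO)/\mc I_i$ restricts to $R'/\pi R'$ on the zero section. Hence it is nonzero and cyclic near the origin of the special fiber. Its annihilator there is generated by the determinant of the inclusion, which defines a multiple of the special fiber. Consequently, the quotient restricts to a line bundle $L_i$ on a neighborhood of $0$ in the special fiber.

    The quotient $L_1$ defines a morphism $u$ from this neighborhood to $\PP^N$ with $u(0) = v$. Since $S_{\delta-1} \mc I_1 \subset \mc I_\delta$, the surjection onto $L_\delta$ factors through $u^*\OO(\delta)$. Both are line bundles, so $L_\delta = u^*\OO(\delta)$. Each $Q_j$ maps $\mc M^{-1}$ into $\mc I_\delta$, so $Q_j(u) = 0$. \Cref{lem:morphisms}(2) now gives (4).

    Finally, replace $\mc W^\circ$ by $\mc W^\circ \oplus \mc W^\circ$ and each $\gamma$ by $\left(\begin{smallmatrix} 1 & \gamma \\ 0 & 1 \end{smallmatrix}\right)$. Add the constraints $\left(\begin{smallmatrix} 1 & 1 \\ 0 & 1 \end{smallmatrix}\right)$ and $\left(\begin{smallmatrix} 1 & 0 \\ 1 & 1 \end{smallmatrix}\right)$ on $\mc B$. These two matrices generate the ring of integral $2 \times 2$ matrices. Hence the lattices satisfying the new constraints are exactly the $\mc W \oplus \mc W$, where $\mc W$ satisfies the old ones.
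\end{proof}

\section{Constructing \texorpdfstring{$X_c$}{Xc}}\label{sec:construction}

We now construct $X_c$ from the data of \Cref{prop:lattices}. The center of the blow-up will be a family of copies of $\PP(W)$ parametrized by a curve $T$. Each constraint will be recorded by linear relations among triples of these copies.

\subsection{The Embedding of the Center}

Let $\mc T \subset \PP^{5s}_R$ be a smooth complete intersection curve of positive genus that contains the $5s+1$ coordinate points. Over $k$, such a curve exists by Bertini's theorem, in the form \cite[Theorem~1.2]{PoonenBertini} when $k$ is finite. We lift its equations to $R$, lifting zero coefficients to zero. The coordinate points form a set $\Theta$ of disjoint sections of $\mc T$. We label them by $0$ and by the pairs $(j, i)$ with $1 \le j \le s$ and $1 \le i \le 5$.

\begin{definition}
    Let $N(W) \subset W^\Theta$ be the sheaf of tuples $(\omega_\theta)_{\theta \in \Theta}$ such that, for every $j$,
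    \begin{equation}\label{eq:triples}
        \omega_{j,3} = \omega_0 + \omega_{j,1}, \qquad \omega_{j,4} = \omega_0 + \omega_{j,2}, \qquad \omega_{j,5}|_{\Delta_j} = \omega_{j,1}|_{\Delta_j} + \gamma_j\big(\omega_{j,2}|_{\Delta_j}\big).
    \end{equation}
    If a lattice $\mc W$ satisfies the constraints, define $N(\mc W) \subset \mc W^\Theta$ by the same equations.
\end{definition}

\begin{lemma}\label{lem:pairs}
    The sheaf $N(W)$ is locally free, and its projection onto any two factors of $W^\Theta$ is surjective. The same holds for $N(\mc W)$.
\end{lemma}
\begin{proof}
    We have $N(W) \cong W^{2s+1} \oplus \bigoplus_j \mc I_{\Delta_j} W$, and each ideal sheaf $\mc I_{\Delta_j}$ is zero or invertible. This proves the first assertion. Locally, lift $\gamma_j$ to an automorphism $\tilde\gamma_j$ of $W$, and consider the tuples with $\omega_{j,5} = \omega_{j,1} + \tilde\gamma_j \omega_{j,2}$. Every entry is then a combination, with invertible coefficients, of one or two of the free entries $\omega_0$, $\omega_{j,1}$, $\omega_{j,2}$. Distinct entries involve distinct sets of free entries, so any two can be prescribed. The argument applies to $\mc W$ because the unipotent maps $\gamma_j$ are automorphisms of $\mc W|_{\Delta_j}$.
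\end{proof}

Put $b = (5s+1)^2$ and
\[
    V \coloneqq N(W) \oplus W^b.
\]
Its rank $\nu$ is independent of $c$, and $\nu \ge 36w \ge 4(w+2) + 6$. Fix an integer $e \ge (2\nu+1)^\nu$ such that $H^1(T_0, \OO(e)) = 0$, and put $\mc A = \OO_{\mc T}(e)(\Theta)$, with generic fiber $A$. Trivialize $\mc A$ along $\Theta$. For each $\theta \in \Theta$, choose a section $\epsilon_\theta$ of $\mc A$ that equals $1$ along $\theta$ and vanishes along the rest of $\Theta$.

Let $t_0, \dots, t_{5s}$ be the coordinates on $\PP^{5s}$, and let $\sigma_1, \dots, \sigma_b$ be the monomials $t_i^{e-1} t_j$. They generate $\mc A(-\Theta)$ and define a closed embedding of $\mc T$. Viewing them as sections of $\mc A$, define
\begin{align*}
    \Phi \colon V &\to W \otimes H^0(T, A) \\
    \big((\omega_\theta), (\omega'_i)\big) &\mapsto \sum_{\theta} \omega_\theta \otimes \epsilon_\theta + \sum_{i} \omega'_i \otimes \sigma_i.
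\end{align*}

We call a homomorphism $V \to W \otimes H^0(T, A)$ \emph{separating} if
\[
    V|_\beta \to W|_\beta \otimes H^0(\zeta, A|_\zeta)
\]
is surjective for every geometric point $\beta$ of $B$ and every subscheme $\zeta \subset T_\beta$ of length two. A separating homomorphism defines a closed embedding $\PP(W \boxtimes A) \hookrightarrow \PP(V)$. Indeed, every length two subscheme of the fiber over $\beta$ lies in some $\PP(W|_\beta) \times \zeta$, and the latter is embedded. We use the same terminology over $R$.

\begin{lemma}\label{lem:separating}
    The homomorphism $\Phi$ is separating. If a lattice $\mc W$ over $R$ satisfies the constraints, then $\Phi$ extends to a separating homomorphism $N(\mc W) \oplus \mc W^b \to \mc W \otimes H^0(\mc T, \mc A)$.
\end{lemma}
\begin{proof}
    By the choice of the $\sigma_i$, the summand $W^b$ surjects onto the sections over $\zeta$ that vanish on $\zeta \cap \Theta$. By \Cref{lem:pairs}, the summand $N(W)$ surjects onto the sections over $\zeta \cap \Theta$. The proof over $R$ is identical.
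\end{proof}

To obtain the second condition in \eqref{cond:center}, we perturb $\Phi$ without changing its values along $\Theta$. Let $\iota \colon \OO_{\mc B} \to \mc W^\circ$ be the inclusion of a trivial summand. By \Cref{prop:lattices}(2), there are homomorphisms
\[
    \lambda_1, \dots, \lambda_\nu \colon (\mc W^\circ)^\Theta \oplus (\mc W^\circ)^b \to \OO_{\mc B}
\]
whose restrictions form a basis of $V_\eta^\vee$. Put $e_i = (2\nu+1)^i$ and $\psi_i = t_0^{e - e_i} t_1^{e_i} \in H^0(\mc T, \mc A(-\Theta))$. Since $t_1/t_0$ is nonconstant on $T$, the monomials of degree $2\nu$ in $\psi_1, \dots, \psi_\nu$ are linearly independent. Define
\[
    \Psi \coloneqq \sum_{i=1}^{\nu} (\iota \circ \lambda_i) \otimes \psi_i \colon V \to W \otimes H^0(T, A).
\]

\begin{lemma}\label{lem:perturbation}
    For all but finitely many integers $a \ge 2$, the homomorphism $\Phi + \pi^a \Psi$ is separating, and the embedding that it defines satisfies \eqref{cond:center}.
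\end{lemma}
\begin{proof}
    Consider $\Phi + z\Psi$ for a scalar $z$. Being separating is an open condition on $z$, since $B \times \Sym^2 T$ is proper. It holds for $z = 0$ by \Cref{lem:separating}.

    The projection of $W$ onto its trivial summand defines a copy of $T_\eta$ in $\PP(W \boxtimes A)_\eta$. Take the basis of $V_\eta$ dual to the $\lambda_i$. On this curve, its elements restrict to sections of the form $\phi_i + z\psi_i$, with $\phi_i$ independent of $z$. The monomials of degree $2\nu$ in these sections are linearly independent for all but finitely many $z$, because their leading coefficients in $z$ are linearly independent. For such $z$, no hypersurface of degree $2\nu$ contains $Z_\eta$.
\end{proof}

\subsection{Models of the Blow-up}

We have now assembled everything needed for the construction.

\Construction
\begin{proof}
    Let $a \ge 2$ be the least integer satisfying \Cref{lem:perturbation}. Let $Z \subset \PP(V)$ be the subvariety defined by $\Phi + \pi^a \Psi$, and let $X_c$ be the blow-up along $Z$. It is a smooth projective variety of dimension $n = \nu + 1$, which is independent of $c$.

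    The system \eqref{eq:system}, the curves $\mc J$ and $\mc T$, and the chosen sections of $\mc A$ are fixed once and for all. The remaining steps are computations of kernels, global sections, images, and Rees algebras of explicit coherent sheaves, which can be done with Gr\"obner bases. The conditions on $a$ are decidable by elimination theory and linear algebra. Hence equations for $X_c$ can be computed from $c$.

    Suppose that $c \in \Sigma$. Take $\mc W$ as in \Cref{prop:lattices}(3), and put $\mc V = N(\mc W) \oplus \mc W^b$. Since $\pi \mc W^\circ \subset \mc W \subset \mc W^\circ$ and $a \ge 2$, we have
    \[
        \pi^a \Psi(\mc V) \subset \pi \mc W \otimes H^0(\mc T, \mc A).
    \]
    Thus $\Phi + \pi^a \Psi$ extends to $\mc V$ and agrees with $\Phi$ on the special fiber. By \Cref{lem:separating,lem:perturbation}, it defines a closed embedding $\PP(\mc W \boxtimes \mc A) \hookrightarrow \PP(\mc V)$ of smooth projective $R$-schemes. The blow-up along this embedding is a smooth projective model of $X_c$.

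    Conversely, suppose that $X_c$ has a smooth model over an extension $R'$. After enlarging $R'$, we may assume that it is complete with algebraically closed residue field. Condition \eqref{cond:center} is preserved by field extensions, so \Cref{thm:rigidity} gives lattices $\mc V$ and $\mc F$ over $R'$. For $\theta \in \Theta$, the restriction $\mc W_\theta \coloneqq \mc F|_{\mc B \times \theta}$ is a lattice in $W$. The surjection $\mc V \to \mc W_\theta$ is given by the coordinate $\omega_\theta$, because the $\sigma_i$ and $\psi_i$ vanish along $\Theta$. For $\theta \ne \theta'$, the subbundles $\PP(\mc W_\theta)$ and $\PP(\mc W_{\theta'})$ of $\PP(\mc V)$ are disjoint. Equivalently,
    \begin{equation}\label{eq:surjective}
        (\omega_\theta, \omega_{\theta'}) \colon \mc V \to \mc W_\theta \oplus \mc W_{\theta'}
    \end{equation}
    is surjective.

    Consider the relation $\omega_{j,3} = \omega_0 + \omega_{j,1}$. By \eqref{eq:surjective}, each of the three lattices $\mc W_0$, $\mc W_{j,1}$, $\mc W_{j,3}$ contains the other two. Hence $\mc W_{j,1} = \mc W_0$. The second relation in \eqref{eq:triples} gives $\mc W_{j,2} = \mc W_0$ in the same way. Surjectivity is preserved by restriction to $\Delta_j$, so the third relation gives
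    \[
        \gamma_j\big(\mc W_{j,2}|_{\Delta_j}\big) = \mc W_{j,1}|_{\Delta_j}.
    \]
    Therefore $\mc W_0$ satisfies all the constraints, and $c \in \Sigma$ by \Cref{prop:lattices}(4).
\end{proof}

\section{Applications}\label{sec:applications}

We conclude by deriving the two undecidability theorems from \Cref{thm:construction} and examining the invariants of the varieties $X_c$.

\subsection{Good Reduction and Smooth Fillings}

The two cases of \Cref{thm:construction} are far enough apart that one sequence of varieties handles every variant of each problem.

\GoodReduction
\begin{proof}
    Apply \Cref{thm:construction} with $R = \ZZ_{(p)}$. Each property in the statement holds for $X_c$ if and only if $c \in \Sigma$. An algorithm deciding it in dimension $n$ would therefore compute $\Sigma$.
\end{proof}

The same proof applies over any number field, at any prime above $p$.

\Filling
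\begin{proof}
    Apply \Cref{thm:construction} with $R = \QQ[t]_{(t)}$. Every ring $\CC[[t^{1/e}]]$ is an extension of $R$, so either property holds for $X_c$ if and only if $c \in \Sigma$.
\end{proof}

\subsection{Motives and Fundamental Groups}

The classical criteria for good reduction use Galois actions on cohomology or on fundamental groups. These invariants do not vary in our sequence.

\begin{proposition}
    The varieties $X_c$ are all birational over $K$, and their Chow motives are all isomorphic. In particular, the \'etale fundamental group of $X_c$ and the Galois representations on its $\ell$-adic cohomology groups are independent of $c$.
\end{proposition}
\begin{proof}
    Each $X_c$ is birational to $B \times \PP^{\nu-1}$. By the projective bundle and blow-up formulas, its motive is a direct sum of Tate twists of the motives of $B$ and $B \times T$. The twists and their multiplicities depend only on $\nu$ and $w$.
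\end{proof}

\begin{remark}
    The dimension $n$ is large, and we have not tried to minimize it. The varieties $X_c$ are uniruled, so our results do not address the problem for minimal varieties. Finally, some authors allow models that are algebraic spaces, as in \cite{LM}. The proof of \Cref{prop:projective} uses affine open neighborhoods, and we make no claim about that variant.
\end{remark}

\end{document}
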